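\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\ol}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title[Wulff symmetry for arbitrary nonlinearities]{Wulff symmetry of solutions to anisotropic and weighted diffusion equations with arbitrary nonlinearities}
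\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a uniformly elliptic norm, $\Si\subseteq\RR^N$ a convex cone, and $w$ a weight of homogeneity $\la\ge0$ with $w^{1/\la}$ concave. We consider bounded nonnegative weak solutions of
\[
-\dv\{w\,H(\na u)^{p-1}\na H(\na u)\}=f(u)\,w
\]
in the intersection of $\Si$ with a Wulff ball centered at the vertex, with Dirichlet data on the spherical part of the boundary and Neumann data on the lateral part. We prove that they are Wulff-radial for every $1<p<\infty$ and every locally bounded $f\ge0$. This removes the growth restriction on $f$ that Dipierro, Poggesi and Valdinoci need when $p<N+\la$, as well as their boundary regularity assumptions, and it allows a general norm and a weight at the same time.

For $f$ of arbitrary sign we prove local Wulff symmetry. As consequences, the Gidas--Ni--Nirenberg theorem and Serrin's theorem, with general nonlinearity, hold for the Finsler Laplacian in all dimensions and in all convex cones. The main tool is an inequality of Heintze--Karcher type for solutions, which is opposite to the Pohozaev inequality.
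\end{abstract}

\keywords{Symmetry, convex cones, Finsler $p$-Laplacian, Heintze--Karcher inequality}
\maketitle

\section{Introduction}

The symmetry theorems of Serrin \cite{S} and Gidas--Ni--Nirenberg \cite{GNN} are proved by reflecting a solution across hyperplanes. Reflections are of no use for a general norm, in a general convex cone, or in the presence of a weight. This paper gives a symmetry proof that covers these three situations together, and that requires neither continuity nor a growth condition of the nonlinearity.

For the Euclidean ball, Brock \cite{Br1,Br2} used continuous Steiner symmetrization to prove radial symmetry for continuous $f\ge0$, and a local form of symmetry when $f$ changes sign. Berestycki--Pacella \cite{BP} adapted moving planes to spherical sectors of amplitude at most $\pi$; see \cite{Y} for recent work in this direction. Both methods depend on the Euclidean structure.

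A different approach, due to P.-L.~Lions \cite{L} for $p=N=2$, sets the isoperimetric inequality against the Pohozaev identity. It was carried to $p=N$ by Kesavan--Pacella \cite{KP}, to general norms with $p=N$ by Belloni--Ferone--Kawohl \cite{BFK}, and to $p\ne N$ by Serra \cite{Se}. The work closest to ours is that of Dipierro--Poggesi--Valdinoci \cite{DPV}, who treat norms, cones and weights. With $D$ the sum of the dimension and the degree of the weight, they assume that $f\ge0$ and that
\begin{equation}\label{old}
p\ge D,\qquad\text{or}\qquad p<D\ \text{ and }\ \phi\le f\le\frac{Dp}{D-p}\,\phi\ \text{ for some nonincreasing }\phi\ge0.
\end{equation}
Their main theorem states that almost all superlevel sets are isoperimetric, and that $H(\na u)$ is constant on almost all level sets. Radial symmetry is deduced when the weight is constant or the norm is Euclidean. Condition \eqref{old} originates in \cite{Se} and persists in the quantitative theory \cite{CL}. For $p<D$ it excludes, for instance, $f(u)=u^q$ with $q>0$. We are not aware of an earlier symmetry theorem for a general norm and a general nonlinearity when $p<N$.

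We show that \eqref{old} can be dropped altogether. A model case of our results reads as follows.

\medskip
{\em Let $u$ be a bounded positive solution of $-\dv\{H(\na u)\na H(\na u)\}=f(u)$ in a Wulff ball of $\RR^N$, $N\ge2$, with zero boundary values. If $f$ is locally Lipschitz, or if $f$ is nonnegative and locally bounded, then $u$ is constant on the Wulff spheres concentric with the ball.}
\medskip

We now describe the general setting, which is that of \cite{DPV}. Throughout the paper:
\begin{itemize}
\item $N\ge2$, $1<p<\infty$, $p'=p/(p-1)$, and $\Si\subseteq\RR^N$ is an open convex cone with vertex $0$, possibly $\RR^N$.
\item $H\in C^2(\RR^N\setminus\{0\})$ is a norm whose unit sphere has positive principal curvatures, and $H_0$ is the dual norm. The Wulff balls are $B_r(x):=\{H_0(\cdot-x)<r\}$ and $B_r:=B_r(0)$. We set $a(\xi):=H(\xi)^{p-1}\na H(\xi)$.
\item $w\in C(\ol\Si)$ is positive in $\Si$ and positively homogeneous of degree $\la\ge0$. If $\la>0$ then $w^{1/\la}$ is concave, and if $\la=0$ then $w$ is constant. We set $D:=N+\la$.
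\item $f:[0,\infty)\to\RR$ is Borel and locally bounded, $F(t):=\int_0^tf$, and $f_\pm:=\max\{\pm f,0\}$.
\item $\Om$ is a bounded open set such that $\Si\cap\Om$ is nonempty and connected.
\end{itemize}
The problem under study is
\begin{equation}\label{P}
\begin{cases}
-\dv\{w\,a(\na u)\}=f(u)\,w,\quad u\ge0&\text{in }\Si\cap\Om,\\
u=0&\text{on }\Si\cap\pa\Om,\\
\lan a(\na u),\nu\ran=0&\text{on }\pa\Si\cap\Om.
\end{cases}
\end{equation}
Let $X$ be the closure, in the norm $\big(\int_\Si(|v|^p+|\na v|^p)w\big)^{1/p}$, of the Lipschitz functions on $\Si$ whose support has positive distance from $\Si\setminus\Om$. By a \emph{solution} of \eqref{P} we mean a bounded $u\in X$, with $u\ge0$ and $u\not\equiv0$, such that
\begin{equation}\label{weak}
\int_\Si\lan a(\na u),\na\eta\ran\,w=\int_\Si f(u)\,\eta\,w\qquad\text{for all }\eta\in X.
\end{equation}
Solutions are $C^1$ in $\Si\cap\Om$, and we set them equal to $0$ in $\Si\setminus\Om$. We write $M:=\sup u$.

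\begin{thm}\label{thm1}
Let $\Om=B_R$ and $f\ge0$, and let $u$ be a solution of \eqref{P}. Then there are $r_0\in[0,R)$ and a function $U$ such that
\begin{equation}\label{radial}
u(x)=U(H_0(x))\ \text{ in }\Si\cap\Om,\qquad U=M\ \text{ on }[0,r_0],\qquad U'<0\ \text{ on }(r_0,R).
\end{equation}
\end{thm}

\begin{rem}
Theorem \ref{thm1} contains \cite[Theorem 1.1]{DPV} and the symmetry theorems derived from it there. Besides removing \eqref{old}, it yields radial symmetry for every pair $(H,w)$. No classification of isoperimetric sets is needed. Moreover, the solutions in \cite{DPV} are assumed to be globally Lipschitz and $C^1$ up to the boundary, away from the vertex and from $\pa\Si\cap\pa\Om$. Here no regularity is assumed.
\end{rem}

If $f$ changes sign, radial symmetry can fail even for the Laplacian, because bumps may be placed on a plateau \cite{Br2}. Adapting a notion of Brock, we say that $u$ is \emph{locally radial} if for each connected component $\cG$ of $\{x\in\Si\cap\Om:\na u(x)\ne0\}$ there are $c\in\ol\Si$, $0\le r_0<r_1$ and $U\in C^1(r_0,r_1)$, with $U'<0$, such that
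\begin{equation}\label{LS}
\begin{gathered}
\cG=\{x\in\Si:r_0<H_0(x-c)<r_1\},\qquad u=U(H_0(\cdot-c))\ \text{ in }\cG,\\
u\ge U(s)\ \text{ in }\Si\cap B_s(c)\quad\text{for all }s\in(r_0,r_1).
\end{gathered}
\end{equation}
To pass from local to global symmetry we use one-sided conditions of the type introduced by V\'azquez \cite{V} for the strong maximum principle. With the convention $0^{-1/p}=\infty$, they are
\[
(V_t^+)\quad\int_t^{t+1}\Big(\int_t^sf_-\Big)^{-1/p}ds=\infty,
\qquad\qquad
(V_t^-)\quad\int_0^t\Big(\int_s^tf_+\Big)^{-1/p}ds=\infty.
\]

\begin{thm}[Nonlinearities of arbitrary sign]\label{thm2}
Let $\Om=B_R$. Then every solution $u$ of \eqref{P} is locally radial. Suppose in addition that
\begin{equation}\label{V}
\text{for each }t>0,\text{ at least one of }(V_t^+)\text{ and }(V_t^-)\text{ holds},
\end{equation}
and that either $u>0$ in $\Si\cap\Om$ or $(V_0^+)$ holds. Then $u$ satisfies \eqref{radial}.
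\end{thm}

For $p=2$, the next statement covers the full class of nonlinearities of \cite{GNN}.

\begin{cor}[Gidas--Ni--Nirenberg theorem for norms, cones and weights]\label{cor}
Let $\Om=B_R$ and $1<p\le2$. Let $f$ be the sum of a locally Lipschitz function and a nondecreasing function. Then every solution of \eqref{P} that is positive in $\Si\cap\Om$ satisfies \eqref{radial}.
\end{cor}

The same proof applies to the overdetermined problem.

\begin{thm}[Serrin's theorem for norms, cones and weights]\label{thm3}
Let $u$ be a solution of \eqref{P} that is Lipschitz in $\Si$ and positive in $\Si\cap\Om$. Assume that, for some $c_0\ge0$,
\begin{equation}\label{over}
H(\na u(x))\to c_0\qquad\text{as }u(x)\to0,\quad x\in\Si\cap\Om.
\end{equation}
Then $u$ is locally radial. If \eqref{V} holds, then $\Si\cap\Om=\Si\cap B_R(c)$ for some $c\in\ol\Si$ and $R>0$, and $u$ satisfies \eqref{radial} with $H_0(x-c)$ in place of $H_0(x)$.
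\end{thm}

When $\Si=\RR^N$ and $u\in C^1(\ol\Om)$, condition \eqref{over} just says that $H(\na u)=c_0$ on $\pa\Om$. The earlier results that we know for general norms or for cones concern constant $f$. See \cite{CS,WX} for norms, \cite{PT,CR} for cones, and \cite{FZ} for a weak formulation in rough domains, which Theorem \ref{thm3} does not cover. For the Euclidean norm in $\RR^N$ and general $f$, see \cite{S,Br3}.

Let us comment on the proofs. From \cite{L,Se,DPV} we keep the plan of finding an inequality opposite to that of Pohozaev. In those papers the isoperimetric inequality is multiplied, level by level, by a factor involving $f$, and \eqref{old} serves to make this factor nonnegative. We consider instead, for each point $x$, the infimum $m_x(r)$ of $u$ on $\Si\cap B_r(x)$. The energy $|m_x'|^p/p'+F(m_x)$ decreases at a rate controlled by the mean curvature of the level set of $u$ at the point where the infimum is attained. After integration in $r$ and $x$, the curvature is eliminated by the normal-map computation of Heintze--Karcher \cite{HK} and Montiel--Ros \cite{MR}, whose anisotropic version is in \cite{HLMG}. The weight is absorbed by the arithmetic--geometric mean inequality, as in \cite{CRS}. The sign of $f$ plays no role in this argument.

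Section \ref{sec2} collects preliminary facts. Section \ref{sec3} studies the functions $m_x$ and proves the Pohozaev-type inequality. Section \ref{sec4} contains the opposite inequality and its equality case. The theorems are proved in Section \ref{sec5}.

\section{Preliminaries and setting}\label{sec2}

From now on $u$ is a solution of \eqref{P}, and $\La:=1+\sup_{[0,M]}|f|$. Integrals with no specified domain are taken over $\Si$.

The dual norm $H_0$ is strictly convex and $C^2$ away from the origin. For $\xi,z\ne0$ we have
\begin{equation}\label{dual}
H(\na H_0(z))=H_0(\na H(\xi))=1,\qquad\na H(\na H_0(z))=\frac z{H_0(z)},\qquad\na H_0(\na H(\xi))=\frac\xi{H(\xi)}.
\end{equation}
The matrix $D^2H(\xi)$ annihilates $\xi$ and is positive definite on $\xi^\perp$, and $Da(\xi)$ is positive definite.

The weight is locally Lipschitz in $\Si$. If $\la>0$ and $w$ is differentiable at $y\in\Si$, concavity gives
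\begin{equation}\label{weight}
\lan\na\log w(y),z-y\ran\ge-\la,\qquad w(z)\le w(y)\Big(1+\frac{\lan\na\log w(y),z-y\ran}\la\Big)^\la\qquad\text{for }z\in\Si.
\end{equation}
If $\la=0$, the same holds with the last factor read as $1$.

For a function $v$ on $\Si$, let $v_s(x):=v(sx)$. Suppose that $v\in W^{1,1}_{\rm loc}(\Si)$ has bounded support and that $v,\na v\in L^p(w\,dx)$. From $v_s-v=\int_1^s\lan x,\na v(\tau x)\ran\,d\tau$ and $\int v_sw=s^{-D}\int vw$ we obtain
\begin{equation}\label{dil}
\frac{v_s-v}{s-1}\to\lan x,\na v\ran\ \text{ in }L^p(w\,dx)\text{ as }s\to1,\qquad\int\lan x,\na v\ran\,w=-D\int v\,w.
\end{equation}

By \cite{To}, $u\in C^1(\Si\cap\Om)$. We set $g:=H(\na u)$ and
\[
\cR:=\{y\in\Si\cap\Om:\na u(y)\ne0\},\qquad n:=\na H(\na u)\ \text{ in }\cR.
\]
The open set $\cR$ is nonempty, and $u>0$ on it. In $\cR$ the equation is locally uniformly elliptic, so difference quotients give $u\in W^{2,2}_{\rm loc}(\cR)$. Thus $u$ solves there a nondivergence equation with continuous coefficients $Da(\na u)$ and locally bounded right-hand side. The Calder\'on--Zygmund theory \cite[Chapter 9]{GT} gives $u\in W^{2,q}_{\rm loc}(\cR)$ for every $q<\infty$.

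Consequently almost every $y\in\cR$ is a \emph{good point}. By this we mean that $\na u$ and $w$ are differentiable at $y$ and that the equation holds at $y$, namely
\begin{equation}\label{eq}
f(u)=\ka\,g^{p-1}-(p-1)g^{p-2}\lan D^2u\,n,n\ran,\qquad\text{where}\quad\ka:=-\frac{\dv(wn)}w.
\end{equation}
Here we used $\na g=D^2u\,n$.

At a good point, $Dn=D^2H(\na u)D^2u$ maps $\RR^N$ into $T:=(\na u)^\perp$. Its restriction to $T$ is the product of a positive definite operator and a symmetric one, and is therefore diagonalizable. We denote its eigenvalues by $-k_1,\dots,-k_{N-1}$. Then
\begin{equation}\label{curv}
\ka=k_1+\dots+k_{N-1}+\beta,\quad\text{with }\beta:=-\lan\na\log w,n\ran,\qquad\det(I+rDn)=\prod_i(1-rk_i).
\end{equation}

We shall use the normal map
\[
\Psi:\cR\times(0,\infty)\to\RR^{N+1},\qquad\Psi(y,r):=(y+rn(y),r),
\]
whose Jacobian is $\det(I+rDn)$. It is continuous and belongs to $W^{1,q}_{\rm loc}$ for some $q>N+1$. By \cite{MM}, such a map sends null sets to null sets and satisfies the area formula. In particular, the preimage of a null set meets $\{\det D\Psi\ne0\}$ in a null set.

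Finally, we introduce the Borel set
\[
\cA:=\big\{(y,r)\in\cR\times(0,\infty):\ y+rn(y)\in\Si\ \text{ and }\ u\ge u(y)\text{ in }\Si\cap B_r(y+rn(y))\big\}.
\]
The balls $B_r(y+rn(y))$ increase with $r$. Hence $\{r:(y,r)\in\cA\}$ is an interval with endpoints $0$ and some $\rho(y)\in[0,\infty)$. We put $\rho(y)=0$ if it is empty.

\section{Ingredients for the proof of the main results}\label{sec3}

We begin with a comparison principle for barriers whose flux points into the cone.

\begin{lem}\label{comp}
Let $V\subset\RR^N$ be bounded and open, with $V\cap\Si\subset\Om$. Let $\vp\in C^2(V)$, with $\na\vp\ne0$. Assume that $a(\na\vp(z))$ is a positive multiple of $\xi(z)-z$, where $\xi(z)$ ranges in a compact subset of $\Si$, and that
\[
\dv\{w\,a(\na\vp)\}\ge\La w\qquad\text{a.e. in }V\cap\Si.
\]
If the set $\{z\in V\cap\Si:\vp(z)>u(z)\}$ is relatively compact in $V$, then it is empty.
\end{lem}

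\begin{proof}
Let $\eta:=(\vp-u)_+$ in $V\cap\Si$ and $\eta:=0$ elsewhere. Then $\eta=(\chi\vp-u)_+$ for a suitable cutoff $\chi$, so $\eta\in X$.

Let $\delta_\Si:=\operatorname{dist}(\cdot,\pa\Si)$ and $\chi_j:=\min\{1,(j\delta_\Si-1)_+\}$, with $\chi_j:=1$ if $\Si=\RR^N$. Since $\delta_\Si$ is concave in $\Si$, for a.e.\ $z$ near $\pa\Si$ we have
\[
\lan\na\delta_\Si(z),\xi(z)-z\ran\ge\delta_\Si(\xi(z))-\delta_\Si(z)\ge0.
\]
Thus $\lan a(\na\vp),\na\chi_j\ran\ge0$ for large $j$, and integration by parts gives $\int\chi_j\lan a(\na\vp),\na\eta\ran w\le-\La\int\chi_j\eta w$. Letting $j\to\infty$ and subtracting \eqref{weak}, we find
\[
0\le\int\lan a(\na\vp)-a(\na u),\na\eta\ran\,w\le-\int\eta\,w.
\]
Hence $\eta\equiv0$.
\end{proof}

The next lemma takes the place of boundary regularity. Its proof uses a perturbation that is standard for viscosity solutions of Neumann problems.

\begin{lem}\label{lateral}
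Let $y\in\pa\Si$ have a neighborhood whose intersection with $\Si$ lies in $\Om$. Let $\vp_0$ be $C^2$ near $y$. Assume that $\vp_0\le u$ in $\Si$ near $y$, and that $\liminf_{\Si\ni z\to y}(u-\vp_0)(z)=0$. Then $a(\na\vp_0(y))$ is not of the form $\sigma(x-y)$ with $\sigma>0$ and $x\in\Si$.
\end{lem}

\begin{proof}
Suppose that it is. Choose a unit vector $e$ such that $\ell(z):=\lan e,z-y\ran$ is positive in $\Si$, and set
\[
\vp:=\vp_0-|z-y|^2-\ve\ell+A\ell^2,\qquad\xi(z):=z+a(\na\vp(z))/\sigma.
\]
First fix $\ve>0$ so small that $\xi(y)\in\Si$. This condition does not involve $A$, and it implies $\na\vp(y)\ne0$. Then, using that $Da$ is positive definite, fix $A>0$ so large that $\dv a(\na\vp)>\La+\sigma\la$ at $y$.

Let $V$ be a Euclidean ball centered at $y$, of small radius $\tau<\ve/A$. By continuity, $\xi(V)$ lies in a compact subset of $\Si$. By \eqref{weight}, $\dv\{w\,a(\na\vp)\}\ge\La w$ a.e.\ in $V\cap\Si$. Also, $\vp\le u-|z-y|^2$ in $V\cap\Si$. So the set where $\vp+\tau^2/4>u$ is nonempty and contained in $\{|z-y|<\tau/2\}$. This contradicts Lemma \ref{comp}.
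\end{proof}

For $x\in\Si\cap\Om$ we define
\[
d(x):=\inf_{z\in\Si\setminus\Om}H_0(z-x),\qquad m_x(r):=\inf_{\Si\cap B_r(x)}u\quad\text{for }0<r<d(x).
\]
The function $m_x$ is nonincreasing. It is upper semicontinuous in $(x,r)$, so the objects built from it below are jointly measurable. We omit $x$ from the notation when it is fixed. The following is a version of Hadamard's three-spheres theorem.

\begin{lem}\label{three}
The function $m$ is locally Lipschitz in $(0,d)$. On the set where it is differentiable, the function $r^{D-1}|m'(r)|^{p-1}+\La r^D/D$ is nondecreasing.
\end{lem}

\begin{proof}
Fix $0<r_1<r_2<d$. For $k\ge\La r_1^D/D$, define $\psi$ by
\[
\psi(r_1)=m(r_1),\qquad-\psi'(r)=\big[r^{1-D}(k-\La r^D/D)_+\big]^{1/(p-1)}.
\]
Choose $k$ so that $\psi(r_2)=m(r_2)$. We claim that $m\ge\psi$ on $[r_1,r_2]$.

To prove this we may assume $m(r_1)>m(r_2)$. Let $r_3\in(r_1,r_2]$ be the first point at which $\psi=m(r_2)$. Given $\ve>0$, choose $r_0\in(0,r_1)$ with $\psi(r_0)-\ve<m(r_1)$. Write $s=H_0(z-x)$, and let $\vp:=\psi(s)-\ve$ in $V:=\{r_0<s<r_3\}$. By \eqref{dual}, $a(\na\vp)=|\psi'|^{p-1}(x-z)/s$. Hence, by \eqref{weight},
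\[
\frac{\dv\{w\,a(\na\vp)\}}w\ge-\big(|\psi'|^{p-1}\big)'-\frac{D-1}s|\psi'|^{p-1}=\La.
\]
We have $\vp<m(r_1)\le u$ where $s<r_1$, and $\vp<m(r_2)\le u$ where $s$ is close to $r_3$. Lemma \ref{comp} gives $\vp\le u$ in $V\cap\Si$. The claim follows as $\ve\to0$.

If $r_1$ ranges in a compact subset of $(0,d)$ and $r_2-r_1$ is small and fixed, then $k$ stays bounded, because $\psi(r_1)-\psi(r_2)\le M$. So the claim gives $0\le m(r_1)-m(r)\le C(r-r_1)$ for $r\in(r_1,r_2)$, which is the Lipschitz bound. If $m$ is differentiable at $r_1$ and $r_2$, the claim also gives $|m'(r_1)|\le|\psi'(r_1)|$ and $|m'(r_2)|\ge|\psi'(r_2)|$. Therefore
\[
r_1^{D-1}|m'(r_1)|^{p-1}+\La r_1^D/D\le k\le r_2^{D-1}|m'(r_2)|^{p-1}+\La r_2^D/D.\qedhere
\]
\end{proof}

Let $h=h_x$ be the right-continuous representative of $|m_x'|^{p-1}$, and set
\[
Q_x:=\frac{h_x^{p'}}{p'}+F(m_x),\qquad\gamma(x):=\lim_{r\uparrow d(x)}h_x(r)^{1/(p-1)}\in[0,\infty].
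\]
By Lemma \ref{three} the limit exists. Moreover, on each compact subinterval of $(0,d)$ the function $h+Cr$ is nondecreasing for some $C$, and so the same is true of $Q+Cr$. Consequently
\begin{equation}\label{Qint}
Q(r_2)-Q(r_1)\ge\int_{r_1}^{r_2}Q'(r)\,dr\qquad\text{for }0<r_1<r_2<d.
\end{equation}
For small $r$, the value $|m'(r)|$ lies between the minimum and the maximum of $g$ on $\ol{B_r(x)}$. To see the lower bound, move a minimum point of $u$ in the direction $-n$. Since $u$ is $C^1$ near $x$, it follows that
\begin{equation}\label{Q0}
Q_x(0^+)=\frac{g(x)^p}{p'}+F(u(x)).
\end{equation}

We call $r\in(0,d)$ \emph{regular} if $h$ is differentiable at $r$ and $(F\circ m)'(r)=f(m(r))m'(r)$. Almost every $r$ is regular. At a regular $r$ we have $m'(r)=-h(r)^{1/(p-1)}$. If also $h(r)>0$, then $m$ has a second order Taylor expansion at $r$, and $h'=-(p-1)|m'|^{p-2}m''$ there. A \emph{contact point} for $(x,r)$ is a point $y\in\Si\cap\pa B_r(x)$ with $u(y)=m_x(r)$.

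\begin{lem}\label{contact}
Let $r$ be regular for $x$.
\begin{enumerate}[(i)]
\item If $h(r)=0$, then $Q'(r)=0$. If $h(r)>0$, then a contact point exists.
\item Every contact point $y$ satisfies $g(y)=|m'(r)|$. If $y\in\cR$, then $(y,r)\in\cA$ and $\Psi(y,r)=(x,r)$.
\item If a contact point $y$ is good, then the matrix
\[
\Theta:=D^2u(y)-m''(r)\,\na H_0(y-x)\otimes\na H_0(y-x)-m'(r)\,D^2H_0(y-x)
\]
is positive semidefinite, and, with $\ka$, $g$ and $n$ evaluated at $y$,
\begin{equation}\label{Qprime}
Q'(r)=-\ka\,g^p+(p-1)g^{p-1}\lan\Theta n,n\ran.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Since $m$ is continuous, its definition gives
\begin{equation}\label{below}
u(z)\ge m(H_0(z-x))\qquad\text{for }z\in\Si\text{ with }0<H_0(z-x)<d.
\end{equation}

(i) The first assertion is clear. Let $h(r)>0$, and take $z_j\in\Si\cap B_r(x)$ with $u(z_j)\to m(r)$ and $z_j\to y\in\ol\Si$. Since $m'(r)<0$, we have $H_0(y-x)=r$. Choose a quadratic polynomial $\psi$ that lies below $m$ near $r$ and is tangent to it at $r$. Then $\vp_0:=\psi(H_0(\cdot-x))$ lies below $u$ near $y$ by \eqref{below}, and $(u-\vp_0)(z_j)\to0$. Also, $a(\na\vp_0(y))$ is a positive multiple of $x-y$. Lemma \ref{lateral} shows that $y\notin\pa\Si$, so $y$ is a contact point.

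(ii) Equality holds in \eqref{below} at $y$, so $\na u(y)=m'(r)\na H_0(y-x)$. By \eqref{dual}, $g(y)=|m'(r)|$, and $n(y)=(x-y)/r$ if $y\in\cR$.

(iii) Comparing second order expansions in \eqref{below} gives $\Theta\ge0$. We have $\lan\na H_0(y-x),n\ran=-1$ and $D^2H_0(y-x)n=0$. Thus $\lan\Theta n,n\ran=\lan D^2u\,n,n\ran-m''$, and \eqref{eq} becomes
\[
f(m(r))=\ka g^{p-1}+h'(r)-(p-1)g^{p-2}\lan\Theta n,n\ran.
\]
Since $Q'(r)=g\,\big(h'(r)-f(m(r))\big)$, we obtain \eqref{Qprime}.
\end{proof}

We close this section with the half of the Pohozaev identity that we need. It follows from convexity, so no boundary regularity is required. Set
\[
\cP(u):=D\int F(u)\,w+\frac{p-D}p\int g^p\,w.
\]

\begin{lem}[Pohozaev-type inequality]\label{poho}
Assume that $\Om=B_R$, or that $u$ is Lipschitz in $\Si$, is positive in $\Si\cap\Om$ and satisfies \eqref{over}. Then
\begin{equation}\label{zero}
m_x(d(x)^-)=0\qquad\text{for a.e. }x\in\Si\cap\Om,
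\end{equation}
and
\[
\cP(u)\ge\frac D{p'}\int_{\Si\cap\Om}\gamma^p\,w.
\]
\end{lem}

\begin{proof}
Let $L:=H^p/p$, $\ve\ge0$, $v:=(u-\ve)_+$ and $s>1$. Almost everywhere in $\Si$,
\[
L(\na v_s)-L(\na v)-\lan a(\na u),\na v_s-\na v\ran\ge\frac{g^p}{p'}\big(\mathbf 1_{\{u>\ve\}}-\mathbf 1_{\{u_s>\ve\}}\big).
\]
Indeed, this is the convexity of $L$ where $u,u_s>\ve$, it is Young's inequality where $u\le\ve<u_s$, and it is an equality elsewhere. If $v_s\in X$, we integrate and use \eqref{weak} to get
\begin{equation}\label{conv}
(s^{p-D}-1)\int L(\na v)\,w-\int f(u)(v_s-v)\,w\ge\frac1{p'}\int g^p\big(\mathbf 1_{\{u>\ve\}}-\mathbf 1_{\{u_s>\ve\}}\big)w.
\end{equation}
By \eqref{dil}, the left-hand side divided by $s-1$ converges, as $s\downarrow1$, to
\[
\cP_\ve:=\int_{\{u>\ve\}}\Big(D\,\big(F(u)-F(\ve)\big)+\frac{p-D}p\,g^p\Big)w.
\]
Note that $\cP_\ve\to\cP_0=\cP(u)$ as $\ve\to0$.

\smallskip
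\emph{The case $\Om=B_R$.} We take $\ve=0$, which is allowed because $u_s\in X$. Write $w\,dx=r^{D-1}dr\,d\varsigma(\theta)$, where $x=r\theta$ and $\theta\in\Si\cap\pa B_1$. Let $\tau:=R-R/s$. For a.e.\ $\theta$ we have $u(R\theta/s)\le\int_{R/s}^Rg(r\theta)\,dr$. By H\"older's inequality, the right-hand side of \eqref{conv} is at least
\[
\frac1{p'}\int_{\Si\cap(B_R\setminus B_{R/s})}g^p\,w\ge\frac{s-1}{p'}\Big(\frac Rs\Big)^D\int_{\Si\cap\pa B_1}\Big(\frac{u(R\theta/s)}\tau\Big)^pd\varsigma.
\]
Let $\gamma_0(\theta):=\liminf_{r\uparrow R}u(r\theta)/(R-r)$. Fatou's lemma gives
\[
\cP(u)\ge\frac{R^D}{p'}\int_{\Si\cap\pa B_1}\gamma_0^p\,d\varsigma=\frac D{p'}\int_{\Si\cap\Om}\gamma_0\big(x/H_0(x)\big)^p\,w.
\]
In particular, $\gamma_0$ is finite a.e. For $x\ne0$ and $\theta=x/H_0(x)$, we have $d(x)=R-H_0(x)$ and $m_x(r)\le u((H_0(x)+r)\theta)$. So if $\gamma_0(\theta)<\infty$, then $m_x(d^-)=0$ and
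\[
\gamma(x)=\lim_{r\uparrow d}\frac{m_x(r)}{d-r}\le\gamma_0(\theta).
\]
This completes the proof in this case.

\smallskip
\emph{The overdetermined case.} Now \eqref{zero} follows from the Lipschitz continuity of $u$. Lemma \ref{contact} and \eqref{over} then give $\gamma\le c_0$.

Fix $\delta>0$ and put $\eta_\delta:=\min\{1,(u/\delta-1)_+\}$. For $s$ close to $1$, \eqref{conv} holds for all $\ve\in(\delta,2\delta)$. We average over these $\ve$, divide by $s-1$ and let $s\downarrow1$. By \eqref{dil},
\[
\frac1\delta\int_\delta^{2\delta}\cP_\ve\,d\ve\ge-\frac1{p'}\int g^p\lan x,\na\eta_\delta\ran\,w=\frac{Dc_0^p}{p'}\int\eta_\delta\,w-\frac1{p'}\int(g^p-c_0^p)\lan x,\na\eta_\delta\ran\,w.
\]
Whether $c_0>0$ or $c_0=0$, \eqref{over} gives $|g^p-c_0^p|\,g\le o(1)\,g^p$ on $\{\delta<u<2\delta\}$ as $\delta\to0$. By \eqref{weak}, the last integral is therefore bounded in absolute value by
\[
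\frac{o(1)}\delta\int_{\{\delta<u<2\delta\}}g^p\,w=o(1)\int f(u)\,\eta_\delta\,w=o(1).
\]
Letting $\delta\to0$, we conclude that $\cP(u)\ge\frac D{p'}\,c_0^p\int_{\Si\cap\Om}w$.
\end{proof}

\section{A Heintze--Karcher inequality for solutions}\label{sec4}

We first estimate the contribution of a single normal ray.

\begin{lem}\label{ray}
At every good point $y$,
\[
\ka_+\int_0^{\rho}w(y+rn)\,|\det(I+rDn)|\,dr\le\frac{D-1}D\,w(y).
\]
If equality holds, then $\rho>0$, $\ka=(D-1)/\rho$, and $Dn=-I/\rho$ on $T$.
\end{lem}

\begin{proof}
We may assume that $\ka>0$ and $\rho>0$. Let $0<r<\rho$ and $x:=y+rn$. Then $y$ is a local minimum point of $u$ on $\ol{B_r(x)}$, and $\na u(y)=-g\na H_0(y-x)$. Hence $D^2u(y)+gD^2H_0(y-x)$ is nonnegative as a quadratic form on $T$. Differentiating the second identity in \eqref{dual}, we get $gD^2H(\na u)D^2H_0(y-x)=I/r$ on $T$. Therefore
\[
I+rDn=r\,D^2H(\na u)\big(D^2u(y)+gD^2H_0(y-x)\big)\qquad\text{on }T.
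\]
This shows that $1-rk_i\ge0$ for all $i$. Also, $r\beta\le\la$ by \eqref{weight}. It follows that
\begin{equation}\label{bounds}
\rho k_i\le1,\qquad\rho\beta\le\la,\qquad\rho\ka\le D-1.
\end{equation}
By \eqref{weight}, \eqref{curv} and the weighted arithmetic--geometric mean inequality,
\[
\frac{w(y+rn)}{w(y)}\,|\det(I+rDn)|\le\Big(1-\frac{r\beta}\la\Big)^\la\prod_i(1-rk_i)\le\Big(1-\frac{r\ka}{D-1}\Big)^{D-1}.
\]
Finally,
\[
\ka\int_0^\rho\Big(1-\frac{r\ka}{D-1}\Big)^{D-1}dr=\frac{D-1}D\Big[1-\Big(1-\frac{\rho\ka}{D-1}\Big)^D\Big].
\]
This proves the inequality. Equality forces $\rho\ka=D-1$, and hence $\rho k_i=1$ for all $i$ by \eqref{bounds}. Since $Dn|_T$ is diagonalizable, it then equals $-I/\rho$.
\end{proof}

\begin{thm}\label{HKthm}
Let $u$ be a solution of \eqref{P} satisfying \eqref{zero}. Then
\begin{equation}\label{HKineq}
\cP(u)\le\frac D{p'}\int_{\Si\cap\Om}\gamma^p\,w.
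\end{equation}
If equality holds, then:
\begin{enumerate}[(i)]
\item for a.e.\ $x\in\Si\cap\Om$, the function $Q_x$ is continuous and nonincreasing;
\item $u$ is locally radial, and each profile $U$ in \eqref{LS} satisfies, in the sense of distributions,
\begin{equation}\label{ode}
\big(s^{D-1}|U'|^{p-1}\big)'=s^{D-1}f(U)\qquad\text{in }(r_0,r_1).
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: the inequality.} The image under $\Psi$ of the pairs $(y,r)$ with $y$ not good is a null set. Outside this set we define
\[
K(x,r):=\sum_{y\,:\ (y,r)\in\cA,\ y+rn(y)=x}\ka_+(y)\,g(y)^p.
\]
By the area formula and Lemma \ref{ray},
\begin{equation}\label{Kint}
\int_{\Si\cap\Om}\int_0^{d(x)}K(x,r)\,dr\,w(x)\,dx\le\int_\cR\ka_+g^p\int_0^\rho w(y+rn)\,|\det(I+rDn)|\,dr\,dy\le\frac{D-1}D\int g^p\,w.
\end{equation}
By Lemma \ref{contact} and Fubini's theorem, for a.e.\ $x$ we have $Q_x'\ge-K(x,\cdot)$ a.e.\ in $(0,d(x))$. Then \eqref{Qint} shows that
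\begin{equation}\label{mono}
r\mapsto Q_x(r)+\int_0^rK(x,\tau)\,d\tau\quad\text{is nondecreasing.}
\end{equation}
Comparing the limits at the two endpoints, and using \eqref{Q0} and \eqref{zero}, we get
\[
F(u(x))+\frac{g(x)^p}{p'}\le\frac{\gamma(x)^p}{p'}+\int_0^{d(x)}K(x,r)\,dr.
\]
We multiply by $Dw(x)$, integrate, and use \eqref{Kint}. Since $D/p'-(D-1)=(p-D)/p$, the result is \eqref{HKineq}.

\smallskip
\emph{Step 2: pointwise consequences of equality.} From now on assume equality in \eqref{HKineq}. Then the function in \eqref{mono} is constant for a.e.\ $x$. This proves (i), and it gives $Q_x'(r)=-K(x,r)$ for a.e.\ $(x,r)$. Moreover, equality holds in Lemma \ref{ray} at a.e.\ $y\in\cR$. We claim that, a.e.\ in $\cR$,
\begin{equation}\label{umb}
\rho>0,\qquad Dn=-I/\rho\ \text{ on }T,\qquad\ka=(D-1)/\rho,\qquad\na g\text{ is parallel to }\na u.
\end{equation}
Only the last assertion remains to be proved.

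Let $(y,r)\in\cA$ and $x=y+rn(y)$. Since $u(y)>0$, we have $x\in\Si\cap\Om$ and $r\le d(x)$. If $r<d(x)$, then $y$ is a contact point for $(x,r)$. For a.e.\ $y$ and all $r\in(0,\rho(y))$, the Jacobian of $\Psi$ equals $(1-r/\rho)^{N-1}>0$, so preimages of null sets can be discarded. Thus, for a.e.\ $y\in\cR$, we can choose $r\in(0,\rho(y))$ such that $r<d(x)$, $r$ is regular for $x$, and
\[
Q_x'(r)=-K(x,r)\le-\ka(y)g(y)^p.
\]
By \eqref{Qprime}, $\lan\Theta n,n\ran=0$. Since $\Theta\ge0$, this gives $\Theta n=0$. Hence $\na g=D^2u\,n=-m''(r)\na H_0(y-x)$, which is parallel to $\na u(y)$.

\smallskip
\emph{Step 3: the form of $u$ near a point $y_0\in\cR$.} Take a $C^1$ parametrization $Y(\zeta,t)$ of a neighborhood of $y_0$, defined on a box, such that $u(Y(\zeta,t))=t$. By \eqref{umb}, the $W^{1,q}$ function $g\circ Y$ does not depend on $\zeta$. So $g=G(u)$ near $y_0$, with $G$ positive and absolutely continuous. Equation \eqref{eq} now reads
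\[
f(u)=\ka\,G(u)^{p-1}-G(u)\,(G^{p-1})'(u).
\]
Therefore $\ka$, and with it $\rho$, coincides a.e.\ with a function of $u$, say $\rho=\bar\rho(u)$.

By \eqref{umb} again, for a.e.\ $t$ the Sobolev map $\zeta\mapsto Y(\zeta,t)+\bar\rho(t)\,n(Y(\zeta,t))$ has zero gradient. Fix such a $t$ slightly larger than $u(y_0)$, and let $c$ be the constant value of this map.

The function $v:=\int_t^ud\tau/G(\tau)$ is $C^1$ near $y_0$, with $H(\na v)=1$. So it is $1$-Lipschitz with respect to $H_0$ in a convex neighborhood of $y_0$. Along any integral curve of the continuous field $n$, it increases at unit rate, while the curve has unit $H_0$-speed. By the strict convexity of $H_0$, these curves are straight segments, and $n$ is constant along them.

If $t$ was chosen close enough to $u(y_0)$, then the segment starting from any $z$ near $y_0$ reaches a point $y=Y(\zeta,t)$, after time $-v(z)>0$. As $y=c-\bar\rho(t)n(y)$, we get $H_0(z-c)=\bar\rho(t)-v(z)$. We have proved that
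\[
u=U(H_0(\cdot-c))\quad\text{near }y_0,\qquad\text{with }U\in C^1\text{ and }U'<0.
\]
In particular, $n(z)=(c-z)/H_0(z-c)$. Since $N\ge2$, this determines $c$, so $c$ is locally constant in $\cR$.

By \eqref{umb}, for a.e.\ $z$ near $y_0$ we have $\rho(z)=H_0(z-c)$, and hence $z+\rho(z)n(z)=c$. Letting $r\uparrow\rho(z)$ in the definition of $\cA$, we find that $c\in\ol\Si$ and
\begin{equation}\label{inside}
u\ge U(s)\quad\text{in }\Si\cap B_s(c).
\end{equation}
This holds for a.e.\ $s$ near $H_0(y_0-c)$, and then for all such $s$ by monotonicity. Finally, \eqref{eq} with $\ka=(D-1)/H_0(\cdot-c)$ is the equation \eqref{ode}. In particular, $U$ is locally $C^{1,1}$.

\smallskip
\emph{Step 4: extension along Wulff spheres.} With $y_0$, $c$ and $U$ as in Step 3, set
\[
s:=H_0(y_0-c),\qquad S:=\Si\cap\pa B_s(c),\qquad E:=(\Si\cap B_s(c))\setminus\{c\}.
\]
By \eqref{inside}, $\Si\cap B_{s'}(c)\subset\Om$ for some $s'>s$. Let $S_0$ be the set of points of $S$ near which $u=U(H_0(\cdot-c))$. It contains $y_0$ and is open in $S$. It is also closed in $S$. Indeed, at a limit point $z\in S$ we have $g(z)=|U'(s)|>0$, and the representation given by Step 3 near $z$ has the same center and, near $s$, the same profile.

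Let $E_0$ be the union of the open segments $(c,z)$ with $z\in S_0$. This is an open subset of $E$, and we claim that it is closed in $E$. A limit point $x\in E$ lies on a segment $(c,y)$ with $y\in\ol{S_0}$. If $y\in\Si$, then $y\in S_0$ and $x\in E_0$.

Suppose instead that $y\in\pa\Si$. Let $\psi$ be a quadratic polynomial that lies below $U$ near $s$ and is tangent to it at $s$. By \eqref{inside}, the function $\vp_0:=\psi(H_0(\cdot-c))$ lies below $u$ in $\Si$ near $y$, and it equals $u$ on $S_0$. The vector $a(\na\vp_0(y))$ is a positive multiple of $c-y$, and hence of $x-y$. As $x\in\Si$, this contradicts Lemma \ref{lateral}. The claim is proved.

Since $E$ is connected, $E_0=E$. For every $z\in S$ the segment $(c,z)$ lies in $E$, so $S_0=S$. Also, $S$ is connected, being the radial projection of $E$ from $c$. Thus the component $\cG$ of $\cR$ that contains $y_0$ contains all of $S$, and $u$ is constant on $S$. This holds for every $y_0\in\cG$, with the same $c$, and the values of $H_0(\cdot-c)$ on $\cG$ form an open interval. Together with \eqref{inside}, this gives \eqref{LS}.
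\end{proof}

\section{Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec5}

It remains to pass from local to global symmetry.

\begin{lem}\label{global}
Assume \eqref{V}, \eqref{zero} and equality in \eqref{HKineq}. Assume also that either $u>0$ in $\Si\cap\Om$ or $(V_0^+)$ holds. Then $\cR$ is connected and, in the notation of \eqref{LS},
\[
\Si\cap\Om=\Si\cap B_{r_1}(c),\qquad u=M\ \text{ in }(\Si\cap\Om)\setminus\cR.
\]
\end{lem}

\begin{proof}
Let $\cG$ be a component of $\cR$, described by \eqref{LS}, and let $t:=U(r_1^-)$. Note that $\Si\cap B_{r_1}(c)\subset\Om$. We first show that
\begin{equation}\label{claim}
\text{if some }z\in\Si\cap\pa B_{r_1}(c)\text{ lies in }\Om,\text{ then }u(z)=t,\ U'(r_1^-)=0,\text{ and }(V_t^+)\text{ fails.}
\end{equation}
Such a point $z$ belongs to $\pa\cG$, so $u(z)=t$ and $\na u(z)=0$. Hence $U'(r_1^-)=0$. By \eqref{ode}, for $s$ near $r_1$,
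\[
-\big(s^{(D-1)p'}|U'|^p\big)'=-p's^{(D-1)p'}|U'|\,f(U)\le C\,|U'|\,f_-(U).
\]
Integrating up to $r_1$, we obtain $|U'(s)|^p\le C\int_t^{U(s)}f_-$. Therefore
\[
\int_t^{U(s)}\Big(\int_t^\tau f_-\Big)^{-1/p}d\tau\le C(r_1-s)<\infty.
\]
The integrand is nonincreasing in $\tau$, so $(V_t^+)$ fails. This proves \eqref{claim}.

Next we show that $t=0$. Suppose that $t>0$. The points $x=c+se$, with $e\in\Si\cap\pa B_1$ and $r_0<s<r_1$, form a nonempty open subset of $\cG$. Choose one at which \eqref{zero} and Theorem \ref{HKthm}(i) hold, and let $r_*:=r_1-s\le d(x)$. For $0<r<r_*$ we have $B_r(x)\subset B_{s+r}(c)$ and $x+re\in\cG$. So \eqref{LS} gives $m_x(r)=U(s+r)$.

Since $m_x(r_*^-)=t>0$, \eqref{zero} forces $r_*<d(x)$. Thus $x+r_*e\in\Om$, and \eqref{claim} applies. It shows that $(V_t^+)$ fails and that $Q_x(r_*)=F(t)$. As $Q_x$ is nonincreasing,
\[
\frac{|m_x'|^p}{p'}\le F(t)-F(m_x)\le\int_{m_x}^tf_+\qquad\text{a.e. in }(r_*,d(x)).
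\]
On this interval $m_x$ decreases from $t$ to $0$. Changing variables, we get
\[
\int_0^t\Big(\int_\tau^tf_+\Big)^{-1/p}d\tau\le(p')^{1/p}\,d(x)<\infty.
\]
So $(V_t^-)$ fails as well, which contradicts \eqref{V}. Hence $t=0$.

By \eqref{claim} and the last assumption of the lemma, no point of $\Si\cap\pa B_{r_1}(c)$ lies in $\Om$. Thus $\Si\cap B_{r_1}(c)$ is open and closed in the connected set $\Si\cap\Om$, and the two sets coincide. This argument applies to every component of $\cR$. So each component contains all points of $\Si\cap\Om$ sufficiently close to a given point of $\Si\cap\pa(\Si\cap\Om)$, and there is only one component. Finally, $\na u=0$ on the convex set $\{x\in\Si:H_0(x-c)\le r_0\}$. Hence $u=U(r_0^+)=M$ on this set.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm2} and \ref{thm3}]
In both settings, Lemma \ref{poho} gives \eqref{zero} and the inequality opposite to \eqref{HKineq}. So equality holds in Theorem \ref{HKthm}, and $u$ is locally radial. Under the additional hypotheses, Lemma \ref{global} applies. This completes the proof of Theorem \ref{thm3}.

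If $\Om=B_R$, then $\Si\cap\pa B_{r_1}(c)=\Si\cap\pa B_R$. Comparing normals by means of \eqref{dual}, we get $(z-c)/r_1=z/R$ for all $z$ in this set. Hence $r_1=R$ and $c=0$, and \eqref{radial} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $f\ge0$, then $f_-\equiv0$, so $(V_t^+)$ holds for every $t\ge0$. The result follows from Theorem \ref{thm2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $t>0$. If $f(t^+)\ge0$, then $f_-(s)\le C(s-t)$ for $s>t$ close to $t$. The integrand in $(V_t^+)$ is then at least a positive multiple of $(s-t)^{-2/p}$, which is not integrable because $p\le2$. If $f(t^+)<0$, then $f(t^-)<0$ as well. So $f_+$ vanishes in a left neighborhood of $t$, and $(V_t^-)$ holds. Thus \eqref{V} is satisfied, and Theorem \ref{thm2} applies.
\end{proof}

\end{document}
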